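\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title{The lifetime of a solitary wave in an external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
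We consider the focusing nonlinear Schr\"odinger equation on the line, with any subcritical power and a slowly varying potential $U(\e x)$ whose well lies above its level at infinity. Newton's equations predict that a solitary wave in the well stays there forever.

We show that this is true above an explicit critical mass and false below it. Below the critical mass, for small $\e$, every solution of bounded energy leaves the well completely, whether or not it is close to a solitary wave. The longest possible stay is $\exp((2S+o(1))/\e)$, where $S$ is an explicit tunnelling action, and solitary waves and their small $H^1$ perturbations last that long. No spectral, genericity or analyticity assumption is made.
\end{abstract}

\section{Introduction}

This paper concerns the fate, on arbitrarily long time scales, of solutions of
\begin{equation}\label{nls}
 i\partial_t\psi=(-\partial_x^2+V)\psi-|\psi|^{2s}\psi,
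 \qquad V(x)=U(\e x),\quad x\in\R,\quad 0<s<2 .
\end{equation}
Here $U$ is a bounded smooth function and $\e>0$ is small. The Cauchy problem is globally well posed in $H^1$ \cite{Caz}, and the mass and energy
\[
 \mathcal N(\psi)=\int|\psi|^2,\qquad
 \mathcal H(\psi)=\int\Big(|\psi_x|^2+V|\psi|^2-\frac{|\psi|^{2s+2}}{s+1}\Big)
\]
are conserved. For $V=0$ there are stable solitary waves $e^{i\mu t}\eta_\mu(x)$, where
\[
 \eta_\mu(x)=((s+1)\mu)^{1/(2s)}\cosh^{-1/s}(s\sqrt\mu\,x).
\]
Their mass is a constant multiple of $\mu^{1/s-1/2}$. We write $\mu(m)$ for the value of $\mu$ which gives mass $m$.

Fr\"ohlich, Gustafson, Jonsson and Sigal \cite{FGJS} proved that, for times of order $1/\e$, a solitary wave in the potential $V$ keeps its shape and its center obeys Newton's equation $\frac12\ddot a=-V'(a)$, up to small corrections attributed to radiation. It is natural to ask how long this particle picture really lasts, and what the radiation does in the end.

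Suppose that $U$ tends to $0$ at infinity and has a well with bottom $X_0$, at height $U_0>0$. A particle in the well never leaves it. A solitary wave resting at the bottom, however, oscillates like $e^{-i\lambda t}$, with
\begin{equation}\label{lam}
 \lambda=U_0-\mu(m).
\end{equation}
If $\lambda>0$, this frequency lies in the continuous spectrum, and Gamow's theory of tunnelling suggests that the wave evaporates in a time $e^{2S/\e}$. Here
\begin{equation}\label{agmon}
 S=d_\lambda(X_0),\qquad
 d_\ell(X)=\min\Big\{\int_{-\infty}^X\sqrt{(U-\ell)_+},\ \int_X^\infty\sqrt{(U-\ell)_+}\Big\}.
\end{equation}
We prove this, and we prove that no other solution with the same mass does better. We state the result here for the simplest geometry; more general potentials are treated in the next section.

\begin{theorem}\label{t1}
Let $U>0$ be smooth, with $U',U''$ bounded and $U(\pm\infty)=0$. Suppose that its only critical points are two local maxima and a local minimum $X_0$, and put $U_0=U(X_0)$. Fix $0<\nu<m$, $E\ge mU_0$, and a compact neighborhood $K$ of $X_0$ lying strictly between the maxima. Define the lifetime of a solution as the Lebesgue measure
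\[
 \mathcal T(\psi)=\Big|\Big\{t\in\R:\int_{\e x\in K}|\psi(t,x)|^2dx\ge\nu\Big\}\Big| .
\]
\begin{enumerate}
\item[(i)] If $\mu(m)<U_0$, then for small $\e$ every solution with $\mathcal N\le m$ and $\mathcal H\le E$ tends to zero in $L^2_{\rm loc}$ as $t\to\pm\infty$, and
\[
 \lim_{\e\to0}\ \e\log\sup_{\mathcal N(\psi)\le m,\ \mathcal H(\psi)\le E}\mathcal T(\psi)=2S .
\]
The solution with datum $\eta_{\mu(m)}(x-X_0/\e)$ attains this exponent. For each $\theta>0$ and small $\e$, it stays within $O(\e)$ in $H^1$ of a solitary wave centered near the bottom of the well for $|t|\le e^{(2S-\theta)/\e}$.
\item[(ii)] If $\mu(m)>U_0$, the solution with this datum stays within $O(\e)$ of such a solitary wave for all time.
\end{enumerate}
\end{theorem}

For example, if $s=1$ and $U=(1+4X^2)e^{-X^2}$, the critical mass is $4$.

The Newtonian limit was first established by Bronski and Jerrard \cite{BJ} and by Fr\"ohlich, Tsai and Yau \cite{FTY}. After \cite{FGJS}, confining potentials were studied in \cite{JFGS}, and Holmer and Zworski \cite{HZ} reached times $\e^{-1}\log(1/\e)$ for the cubic equation. For weak potentials, under spectral hypotheses, Bambusi and Maspero \cite{BM} controlled the mechanical energy of the soliton for times of any polynomial order. Gang and Sigal \cite{GS} proved relaxation to a trapped standing wave, assuming spectral conditions and a Fermi golden rule. Naumkin and Rapha\"el \cite{NR} constructed solitary waves on escaping orbits. These works do not determine a time at which a trapped solitary wave ceases to exist.

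The transition from decay to trapping at a critical strength of the nonlinearity was predicted, by variational and numerical methods, by Moiseyev, Carr, Malomed and Band \cite{MCMB}; see \cite{CHM} for approximate lifetimes. Fleurov and Soffer \cite{FS} studied the tunnelling radiation of an oscillating soliton over finite times. For the linear equation, exponential lifetimes belong to the theory of shape resonances \cite{CDKS,HS}, and Burq \cite{Bu} proved a universal exponential bound on them; see also \cite{Da}. Theorem~\ref{t1}(i) is a nonlinear, large-data counterpart of these results, with the exact exponent. The large-data decay theorems known to us, even for defocusing equations, require a repulsive potential \cite{La1}, weak trapping \cite{La2}, or added damping \cite{LS}. For general potentials, the description in \cite{SS} allows a localized remainder.

Our approach uses only the conservation laws and the local balance of mass and momentum. We test the momentum against an exponential weight of the kind used in the Carleman estimates of \cite{Bu,Da}. The nonlinear term has the wrong sign and is not small, and we control it in two different ways.

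Inside the well, the weight grows faster than any solution of mass $m$ can decay, so the tails dominate the nonlinear cores. This follows from compactness and a rigidity statement, in the spirit of Martel and Merle \cite{MM}. The proof of rigidity uses a nonlinear version of the one-dimensional interaction Morawetz multiplier \cite{CGT,PV}, and a comparison related to that of Brezis and Oswald \cite{BO}.

On the outer slopes of the barrier, we show that mass cannot hang against the force. The key is positivity of the macroscopic stress, proved by a blow-up argument of the type used by Ambrosio and Soner \cite{AS}.

The same weight gives the lower bound on the lifetime. There we correct the Lyapunov functional of \cite{W2,FGJS} by localized mass and momentum terms, as Martel, Merle and Tsai \cite{MMT} did for multi-solitons.

The paper is organized as follows. Section~\ref{s2} contains the general hypotheses and results, and Section~\ref{s3} the balance laws. Sections~\ref{s4} and~\ref{s5} treat the slopes and the tails. The weighted inequality is proved in Section~\ref{s6}, and the upper and lower bounds on the lifetime in Sections~\ref{s7} and~\ref{s8}. Two appendices contain standard material.

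\emph{Notation.} We use the slow variables $X=\e x$, $T=\e t$, and write $\pr{\zeta}{f}=\int\zeta(\e x)f(x)\,dx$. For a set $K$ of the $X$-axis, $\int_Kf$ means $\int_{\e x\in K}f\,dx$. Also $\langle t\rangle=(1+t^2)^{1/2}$. Constants $c,C>0$ never depend on $\e$, on the solution in the class considered, or on the time interval.

\section{Main Result}\label{s2}

We impose the following conditions on the potential.
\begin{enumerate}
\item[(A)] (Regularity) $U\ge0$ is smooth, $U'$ and $U''$ are bounded, and $U(\pm\infty)=0$.
\item[(B)] (Outer slopes) There is a compact interval $\Sigma$ with $U_0:=\min_\Sigma U>0$ such that, at points where $U>0$, we have $U'>0$ to the left of $\Sigma$ and $U'<0$ to the right of $\Sigma$.
\item[(C)] (Well) There are an open interval $\Omega\subset\Sigma$ and $X_0\in\Omega$ such that $U(X_0)=U_0$ and $(X-X_0)U'(X)>0$ on $\Omega\setminus\{X_0\}$.
\end{enumerate}
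Conditions (A) and (B) allow any landscape inside $\Sigma$, any rate of decay at infinity, and compact support. We call the two components of $\{U>0\}\setminus\Sigma$ the \emph{slopes}. For $0<\ell<U_0$, the set $\{U\ge\ell\}$ is a compact interval with $\Sigma$ in its interior.

Fix $m>0$ and $E\in\R$. Let $\cS$ be the set of solutions of \eqref{nls} with $\mathcal N\le m$ and $\mathcal H\le E$. We write $\mu=\mu(m)$, $\eta=\eta_\mu$ and $M_K=\int_K|\psi|^2$, and define $\lambda$, $d_\ell$, $S$ by \eqref{lam} and \eqref{agmon}.

\begin{theorem}[All solutions]\label{t2}
Assume (A), (B) and $\lambda>0$, and let $\theta>0$. For sufficiently small $\e$, every $\psi\in\cS$ satisfies
\begin{equation}\label{main}
 \int_\R\big\langle(\one_{\{U\ge\lambda\}}+|U'|)\,e^{-2d_\lambda/\e},\,|\psi(t)|^2\big\rangle\,dt\le e^{\theta/\e}.
\end{equation}
In particular $M_K(t)\to0$ as $t\to\pm\infty$, for every compact $K\subset\{U>0\}$.

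If also (C) holds, $K\subset\Omega$ is compact and $N>0$, then for sufficiently small $\e$ every $\psi\in\cS$ satisfies
\begin{equation}\label{life}
 |\{t\in\R:M_K(t)\ge\e^N\}|\le e^{(2S+\theta)/\e}.
\end{equation}
\end{theorem}

\begin{theorem}[Solitary waves]\label{t3}
Assume (A)--(C) and $\lambda\neq0$, and let $\theta>0$. There are $\delta_0,C>0$ with the following property. If $\e,\delta\le\delta_0$ and
\[
 \|\psi(0)-\eta(\cdot-a_0)\|_{H^1}\le\delta,\qquad|\e a_0-X_0|\le\delta,
\]
then $\psi(t,x)=e^{i\gamma(t)}\big(\eta(x-a(t))+w(t,x)\big)$, with $\e a(t)\in\Omega$ and
\begin{equation}\label{stab}
 \|w(t)\|_{H^1}^2+U(\e a(t))-U_0\le C(\delta^2+\e^2).
\end{equation}
This holds for $|t|\le e^{(2S-\theta)/\e}$ if $\lambda>0$, and for all $t\in\R$ if $\lambda<0$.
\end{theorem}

\begin{remark}
The number $\delta$ may be independent of $\e$. Since $S$ is continuous in $m$, the two theorems give $|\e\log\mathcal T-2S|\le\theta$ on an $H^1$ ball of data whose radius does not shrink as $\e\to0$. On the logarithmic time scale the evaporation is abrupt and complete: the wave is intact until $e^{(2S-\theta)/\e}$, and outside a set of times of measure $e^{(2S+\theta)/\e}$ less than $\e^N$ of its mass is left in $K$.
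\end{remark}

\begin{remark}
Every nonconstant Newtonian oscillation about $X_0$ spends a fixed fraction of its period in a set $\{d_\lambda\le S'\}$ with $S'<S$. By \eqref{main}, no solution in $\cS$ can carry a fixed amount of mass along that orbit for longer than $e^{(2S'+\theta)/\e}$. This is exponentially shorter than the lifetime at rest.
\end{remark}

\begin{remark}
We do not treat the borderline case $\lambda=0$ or compute the prefactor of the exponential. The proofs are specific to one space dimension.
\end{remark}

\section{Balance of mass and momentum}\label{s3}

The class $\cS$ is invariant under time translations. By the Gagliardo--Nirenberg inequality, its elements are bounded in $H^1$, uniformly in $t$ and $\e$. Put $c_s=2s/(s+1)$ and
\[
 \rho=|\psi|^2,\quad j=2\IM(\bar\psi\psi_x),\quad g=\rho+|\psi_x|^2,\quad
 \Pi=4|\psi_x|^2-\rho_{xx}-c_s\rho^{s+1}.
\]
Then $\rho_t+j_x=0$ and $j_t+\Pi_x=-2V'\rho$; see Appendix~\ref{aA}. Thus, for $Z(x)$ bounded together with three derivatives,
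\begin{equation}\label{vir}
 \cD[Z]:=\frac d{dt}\int Zj=\int\big(4Z'|\psi_x|^2-Z'''\rho-c_sZ'\rho^{s+1}-2ZV'\rho\big).
\end{equation}
In slow variables the balance laws read
\begin{gather}
 \frac d{dT}\pr\zeta\rho=\pr{\zeta'}j,\qquad
 \frac d{dT}\pr\zeta j=\pr{\zeta'}\Pi-2\pr{\zeta U'}\rho,\label{bal}\\
 \pr\zeta\Pi=4\pr\zeta{|\psi_x|^2}-\e^2\pr{\zeta''}\rho-c_s\pr\zeta{\rho^{s+1}}.\label{stress}
\end{gather}
In particular $\pr\zeta\rho$ is Lipschitz in $T$, with constant $C\|\zeta'\|_\infty$. Finally, for any interval $K$ of length at least $\e$,
\begin{equation}\label{sup}
 \sup_{\e x\in K}\rho\le M_K+2M_K^{1/2}\|\psi_x\|_{L^2}\le CM_K^{1/2}.
\end{equation}

\section{Escape from a slope}\label{s4}

In this section we show that mass found in a region where the force does not vanish is also found further downhill at nearby times.

\begin{proposition}\label{p1}
Let $X_1<X_2<X_3<X_4$, with $U'<0$ on $[X_1,X_4]$, and let $N>0$. For small $\e$, every $\psi\in\cS$, every compact interval $J$ of the $T$-axis and every $T\in J$, we have $M_{[X_2,X_3]}(T)\le CQ(T)$, where
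\[
 Q(T)=\int_Je^{-|T-T'|}G(T')\,dT'+e^{-\dist(T,\partial J)}\sup_JM_{[X_1,X_4]}+\e^N,
 \qquad G=\int_{[X_3,X_4]}g .
\]
The reflected statement holds where $U'>0$.
\end{proposition}

The attractive nonlinearity can make $\Pi$ negative. We first show that this does not happen on the macroscopic scale.

\begin{lemma}\label{l1}
If $0\le\zeta\in C_c^2(\R^2)$, then
$\displaystyle\liminf_{\e\to0}\ \inf_{\psi\in\cS}\int\pr{\zeta(T,\cdot)}{\Pi}\,dT\ge0$.
\end{lemma}

\begin{proof}
Take any sequence of solutions with $\e\to0$. Regard $\rho$, $j$, $|\psi_x|^2$ and $\rho^{s+1}$ as measures on the $(T,X)$-plane, through the pairing $\int\pr\cdot\cdot\,dT$. Along a subsequence they converge to Radon measures $\bar\rho$, $\bar j$, $\bar e$, $\bar n$, and $\Pi$ converges to $\bar\Pi=4\bar e-c_s\bar n$. By \eqref{bal} we may also assume convergence of the density at each time, so that $\bar\rho=\bar\rho_T(dX)\,dT$ with $\bar\rho_T(\R)\le m$. We have
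\begin{equation}\label{lim}
 \partial_T\bar\rho+\partial_X\bar j=0,\qquad
 \partial_T\bar j+\partial_X\bar\Pi=-2U'\bar\rho .
\end{equation}
We must show that $\bar\Pi\ge0$. By the differentiation theorem for Radon measures, for $\bar\rho$-almost every point $P=(T_*,X_*)$ there are numbers $u$ and $p=(d\bar\Pi/d\bar\rho)(P)$ such that, on the discs $B_r$ centered at $P$,
\[
 |\bar j-u\bar\rho|(B_r)+|\bar\Pi-p\bar\rho|(B_r)=o(\bar\rho(B_r))\qquad(r\to0).
\]
The negative part of $\bar\Pi$ is at most $c_s\bar n\le C\bar\rho$. So it suffices to prove that $p\ge0$.

Suppose first that $X_*$ is not an atom of $\bar\rho_{T_*}$, and let $\nu>0$. By the Lipschitz bound in \eqref{bal}, the mass in a small interval about $X_*$ is at most $\nu$, for $T$ near $T_*$ and $\e$ small. By \eqref{sup}, $\bar n\le C\nu^{s/2}\bar\rho$ near $P$. Hence $p\ge0$.

If $X_*$ is an atom, the same Lipschitz bound gives $\bar\rho(B_r)\ge cr$. The measures $r^{-1}\bar\rho(P+r\,\cdot)$ have mass at most $2mL$ on each strip $[-L,L]\times\R$, so they have a nonzero limit point $\rho^0$ with the same bound. Rescaling \eqref{lim} gives
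\[
 \partial_T\rho^0+u\partial_X\rho^0=0,\qquad u\partial_T\rho^0+p\partial_X\rho^0=0 .
\]
Thus $(p-u^2)\partial_X\rho^0=0$. A nonzero measure which is finite on these strips is not invariant under translations in $X$. Therefore $p=u^2\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
For $b\in[X_1,X_2]$ write $M_b=M_{[b,X_3]}$. Fix a smooth $\chi\ge0$ which equals $1$ for $X\le X_3$ and $0$ for $X\ge X_4$. Set
\[
 \zeta=(X-b)_+^n\chi,\qquad Y=\pr\zeta\rho,\qquad\text{so that}\qquad
 Y''=\pr{\zeta''}\Pi-2\pr{\zeta'U'}\rho .
\]
We fix $n\ge5$ so large that $-\zeta'U'\ge4\zeta$ on $[b,X_3]$ for all $b$, that $s(n-1)\ge2$, and that $2(n-1)\ge3N$.

\emph{Step 1.} We claim that for every $\nu_0>0$ there is $A\ge1$ such that, for small $\e$,
\begin{equation}\label{base}
 M_{b_0}^2\le\max(\nu_0^2,AQ)\quad\text{on }J,\qquad b_0:=(X_1+X_2)/2.
\end{equation}
Otherwise, after time translations, there is a sequence with $\e\to0$, $M_{b_0}(0)\ge\nu_0$ and $Q(0)\to0$. Then the intervals $J$ exhaust $\R$, and $G\to0$ in $L^1_{\rm loc}$. With $b=X_1$,
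\[
 Y''\ge n(n-1)\pr{(X-b)_+^{n-2}\chi}\Pi+4Y-CG .
\]
By Lemma~\ref{l1}, a locally uniform limit of $Y$ satisfies $Y''\ge4Y$ on $\R$. It is also nonnegative, bounded, and positive at $0$. This is impossible.

\emph{Step 2.} For $y=X-b\ge0$ and any $\nu>0$, Young's inequality gives
\[
 \e^2y^{n-4}+\rho^sy^{n-2}\le\nu y^{n-1}+C_\nu\big(\e^{2(n-1)/3}+\rho^{s(n-1)}\big).
\]
We use half of the force term to absorb $\nu y^{n-1}$. By \eqref{stress} and \eqref{sup}, uniformly in $b$,
\[
 Y''\ge4Y-C(G+M_b^2+\e^N).
\]
The maximum principle on $J$ yields
\[
 Y(T)\le C\int_Je^{-2|T-T'|}(G+M_b^2+\e^N)\,dT'+Ce^{-2\dist(T,\partial J)}\sup_JY .
\]
Note that $Q(T')\le e^{|T-T'|}Q(T)$. Hence, for $b<b'\le X_2$, $\nu\ge0$ and $A\ge1$,
\begin{equation}\label{iter}
 M_b^2\le\nu^2+AQ\ \text{ on }J\quad\Longrightarrow\quad
 M_{b'}\le C_1(b'-b)^{-n}(\nu^2+AQ)\ \text{ on }J,
\end{equation}
with $C_1$ independent of $b,b',\nu,A$.

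\emph{Step 3.} Let $b_{k+1}=b_k+c2^{-k}$, with $b_\infty=\lim b_k<X_2$, and let $\nu_{k+1}=2C_1(b_{k+1}-b_k)^{-n}\nu_k^2$. Choose $\nu_0$ so small that $\nu_k\to0$, and take $A$ from \eqref{base}. We show by induction that $M_{b_k}^2\le\max(\nu_k^2,AQ)$ on $J$. At times when $AQ\ge\nu_k^2$, we have $M_{b_{k+1}}^2\le M_{b_k}^2\le AQ$. At the other times, \eqref{iter} gives $M_{b_{k+1}}\le\nu_{k+1}$. Thus $M_{b_\infty}^2\le AQ$, and one more application of \eqref{iter} gives $M_{X_2}\le CQ$.
\end{proof}

\section{The tail of a solution}\label{s5}

In this section we show that, against a weight which grows faster than $e^{\sqrt\mu\,x}$, any region of large amplitude is dominated by its tail.

\begin{proposition}\label{p2}
Let $B_1,B$ be compact intervals, with $B_1$ in the interior of $B$. Let $k>\sqrt\mu$ be continuous on $B$, let $\varphi'(x)=k(\e x)$, and put $v=e^\varphi\psi$. Given $\beta,\nu>0$, the following holds for small $\e$ and all $\psi\in\cS$. If $\e x_0\in B_1$ and $\rho(t_0,x_0)\ge\beta$, then
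\[
 |v(t_0,x_0)|^2\le\nu\int_\R\int_B\frac{|v_x(t,x)|^2}{\langle t-t_0\rangle^3\langle x-x_0\rangle^2}\,dx\,dt .
\]
\end{proposition}

We deduce this from a statement about the free equation.

\begin{lemma}\label{l2}
Let $\psi$ be a global $H^1$ solution of \eqref{nls} with $V=0$ and with mass $m_0>0$. Suppose that, for some $\kappa>0$,
\begin{equation}\label{tail}
 \int_x^\infty\rho(t,x')\,dx'\le C\langle t\rangle^3e^{-2\kappa x}\qquad(t\in\R,\ x\ge0).
\end{equation}
Then $\kappa^2\le\mu(m_0)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p2}]
Suppose the assertion fails along a sequence with $\e\to0$. The functions $e^{iU(\e x_0)t}\psi(t_0+t,x_0+x)$ are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. A subsequence converges locally uniformly to a nonzero solution $\psi_\infty\in L^\infty H^1$ of the free equation, with mass at most $m$. By uniqueness in this class \cite{Caz}, it is the usual global $H^1$ solution. We may assume that $k(\e x_0)\to k_\infty>\sqrt\mu$. Weak lower semicontinuity gives
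\[
 \iint\langle t\rangle^{-3}\langle x\rangle^{-2}\,|\partial_x(e^{k_\infty x}\psi_\infty)|^2\,dx\,dt<\infty .
\]
Fix $\kappa\in(\sqrt\mu,k_\infty)$. Integrating the derivative from $x=0$, where $\psi_\infty$ is bounded, we find that $\iint\langle t\rangle^{-3}e^{2\kappa x}g_\infty<\infty$. The continuity equation and $|j|\le g$ then give $\int e^{2\kappa x}\rho_\infty(t)\le C\langle t\rangle^3$. This contradicts Lemma~\ref{l2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l2}]
Suppose not. Choose $m_0<m_2<m_1$ with $\kappa_1:=\sqrt{\mu(m_1)}<\kappa$, and then $b\in(0,1)$ with
\[
 c_0:=1-\kappa_1/\kappa-2\kappa_1b>0 .
\]
Below, $L$ is a large fixed number, $|t|\le Ln$, and $n\to\infty$. The constants $C$ do not depend on $L$.

\emph{Step 1: the mass does not move to the left.} We claim that, for large $n$,
\begin{equation}\label{stay}
 \int_{-bn}^\infty\rho(t,x)\,dx\ge m_0/2\qquad(|t|\le Ln).
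\end{equation}
Consider the images of $\rho(nT,x)dx$ under $x\mapsto x/n$. By the continuity equation they converge along subsequences, locally uniformly in $T$, to measures $\bar\rho_T$ of mass $m_0$, with $\bar\rho_T(|X|\ge A)\le C|T|/A$ for all $A>0$. By \eqref{tail}, $\bar\rho_T$ is supported in $(-\infty,0]$.

Test the continuity equation with $\max(-A,\min(X,A))$. The total momentum $\int j$ is conserved, and by Cauchy--Schwarz the part of it in $|X|>A$ is $O((|T|/A)^{1/2})$ in the limit. Letting $A\to\infty$ gives $\int X\,d\bar\rho_T=T\int j$. The left side is nonpositive for both signs of $T$, so it vanishes. Hence $\bar\rho_T$ is concentrated at $0$, which proves \eqref{stay}.

\emph{Step 2: a comparison profile.} Express the density of the soliton of mass $m_1$ as a function $r(y)$ of the mass $y\in(0,m_1)$ lying to its right. The soliton has $\Pi=0$, that is, $-(\log\rho)_{xx}=c_s\rho^s$. Therefore
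\[
 r''=-c_sr^{s-1},\qquad r(0)=r(m_1)=0,\qquad r'(0)=-r'(m_1)=2\kappa_1 .
\]
Define
\[
 q=\frac2{2-s}\,r+(m_1-y)r',\qquad W=qr'-q'r .
\]
Concavity gives $r\le2\kappa_1y$ and $r+(m_1-y)r'\ge0$, so $q>0$. Differentiation gives $rq''=(s-1)r''q$. Hence
\begin{equation}\label{wr}
 W'=-(2-s)c_sqr^{s-1}<0,\qquad W(m_1)=0,\qquad W_0:=W(0)=4m_1\kappa_1^2 .
\end{equation}
In particular $q$, $W$ and $r/y$ lie between positive constants on $(0,m_2]$.

\emph{Step 3: a virial identity in the mass coordinate.} Put $y_0=e^{-n^2}$ and
\[
 h(y)=y^{1/n},\qquad\omega=\frac{hq}{r^2},\qquad
 \Phi(y)=\int_y^{m_2}\omega,\qquad\Psi(y)=\int_{y_0}^y\Phi .
\]
We evaluate these functions at $y(t,x)=y_0+\int_x^\infty\rho(t)$, which stays in a compact subset of $(0,m_2)$ and satisfies $y_t=j$, $y_x=-\rho$. Let
\[
 Y(t)=\int\big[\Psi(y(t,x))-\Psi(y(0,x))\big]dx .
\]
Then $\dot Y=\int\Phi(y)j$ and, by Appendix~\ref{aA},
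\begin{equation}\label{lag}
 \ddot Y=\int\big(2\omega\rho_x^2-\omega'\rho^2\rho_x-c_s\omega\rho^{s+2}\big)dx .
\end{equation}
Set $f=\rho/r(y)\in H^1$, so that $\rho_x=r(f_x-r'f^2)$. Substituting this, and adding the total derivative $\partial_x(hqr'f^3)$ to the integrand, we obtain
\[
 \ddot Y=\int\Big(2hqf_x^2+(hW-h'qr)f^2f_x+c_shqr^{s-1}\rho\,(f^3-f^{s+1})\Big)dx .
\]
Since $s<2$, concavity of $f^{s+1}$ as a function of $f^3$ gives $f^3-f^{s+1}\ge\frac{2-s}3(f^3-1)$. By \eqref{wr}, the last term of the integrand is therefore at least $-\frac13hW'\rho(f^3-1)$. Next,
\[
 3\int hWf^2f_x\,dx=(hW)(y_0+m_0)-(hW)(y_0)+\int(hW)'\rho\,(f^3-1)\,dx .
\]
Finally, since $h'/h=1/(ny)$,
\[
 h'qrf^2|f_x|\le2hqf_x^2+\frac{qr}{8ny}\,h'\rho f^3\le2hqf_x^2+\frac Cn\,h'W\rho f^3 .
\]
The terms containing $W'$ cancel, and we are left with
\begin{equation}\label{Ylow}
 3\ddot Y\ge\Big(1-\frac Cn\Big)\int h'W\rho f^3\,dx-\int h'W\rho\,dx-W_0e^{-n}.
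\end{equation}

\emph{Step 4: $Y$ is uniformly convex.} Let $I_n=[-bn,n^3]$, an interval of the $x$-axis. By \eqref{stay} and \eqref{tail}, $y\ge m_0/2$ at its left end and $y\le2y_0$ at its right end. The measures $h'(y)dy$ concentrate at $y=0$, and $h(2y_0)\to0$. Changing variables from $x$ to $y$, we see that the integrals of $h'W\rho$ over $\R$ and over $I_n$ both equal $W_0+o(1)$. By \eqref{tail},
\[
 \int_{x\in I_n}h'Wr\,dx\le\frac{2\kappa_1W_0}n\int_{x\in I_n}y^{1/n}dx
 \le2\kappa_1W_0\Big(b+\frac1{2\kappa}\Big)+o(1).
\]
Now $f^4\ge4f-3$, that is, $\rho f^3\ge4\rho-3r$. Use this on $I_n$, and use $\rho f^3\ge0$ elsewhere. Then \eqref{Ylow} gives $\ddot Y\ge c_0W_0-o(1)$, uniformly for $|t|\le Ln$. Since $Y(0)=0$, for large $n$,
\begin{equation}\label{Ybig}
 Y(Ln)+Y(-Ln)\ge\tfrac12c_0W_0L^2n^2 .
\end{equation}

\emph{Step 5: an upper bound.} We have $0\le\Phi\le Cy^{1/n-1}$, so $0\le\Psi\le Cn(y-y_0)^{1/n}$. By \eqref{tail}, the region $x\ge-n$ contributes at most $Cn^2$ to $|Y(t)|$ for large $n$. For $x\le-n$ we have $y\ge m_0/2$ by \eqref{stay}, and $\Psi$ is uniformly Lipschitz in that range. This region contributes at most $C\|y(t)-y(0)\|_{L^1}\le C|t|$. Thus $|Y(\pm Ln)|\le Cn^2+CLn$, which contradicts \eqref{Ybig} if $L$ is large.
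\end{proof}

\section{A virial inequality across the barrier}\label{s6}

In this section we construct the weight used in both bounds on the lifetime. We assume (A) and (B), and fix $\theta>0$ and levels $0<\ell'<\ell<U_0$.

By a \emph{ramp} we mean a smooth nondecreasing function $z(X)$, with $z=0$ on $\Sigma$ and $z(-\infty)<0<z(\infty)$, whose derivative is supported in a set $R$ consisting of two compact intervals, one in each slope, on which $U\le\ell'$. Note that $zU'\le0$. Fix a ramp, and a compact interval $D\subset\{U>0\}$ with $R$ in its interior. For a small $\sigma>0$, to be chosen, put
\[
 B=\{U\ge U_0-\sigma\},\quad B_1=\{U\ge U_0-\tfrac\sigma2\},\quad
 B_0=\{U\ge U_0-\tfrac\sigma3\},\quad I=\overline{D\setminus B_0}.
\]
The set $I$ consists of two compact intervals in the slopes, and contains $R$ in its interior. We write
\[
 M^\sharp=M_I\,\one_{\{M_I\ge\e^{4/s}\}} .
\]
By \eqref{sup}, $\rho^s\le C\e^2$ on $I$ when $M^\sharp=0$. Hence, for any function $0\le\xi\le1$,
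\begin{equation}\label{sharp}
 \int_I\xi\rho^{s+1}\le C\e^2\int_I\xi\rho+C(M^\sharp)^{1+s/2}.
\end{equation}

Choose $p\ge0$, with smooth square root, such that $p=0$ on $(-\infty,0]$, $0\le p'\le1$, and $p'=1$ on $[\sigma,\infty)$. Define
\[
 k_\pm=\sqrt{p(U-\ell\pm\sigma\tanh X)},\qquad
 \varphi_+(x)=-\frac1\e\int_{\e x}^\infty k_+,\qquad
 \varphi_-(x)=-\frac1\e\int_{-\infty}^{\e x}k_- .
\]
For $\sigma<\ell-\ell'$ the functions $k_\pm$ vanish on $\{U\le\ell'\}$, and
\begin{equation}\label{k}
 |k_\pm^2-(U-\ell)_+|\le2\sigma .
\end{equation}
Let $\chi_+(X)$ increase smoothly from $0$ to $1$ on a compact interval in the part of the left slope where $U>\ell$. We take this interval so close to the left end of $\{U\ge\ell\}$ that, on it, the first integral in \eqref{agmon} is strictly smaller than the second. Define $\chi_-$ in the reflected way. These cutoffs do not depend on $\sigma$. Set
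\[
 Z_\pm=\chi_\pm(\e x)e^{2\varphi_\pm},\qquad Z_*=Z_+-Z_-,\qquad v_\pm=e^{\varphi_\pm}\psi .
\]
If $\sigma$ is small enough, then $\chi_\pm=1$ and $k_\pm\ge c$ on $B$, and \eqref{k} gives, for small $\e$,
\begin{gather}
 e^{-(2d_\ell(\e x)+\theta)/\e}\le Z_++Z_-\le e^{-(2d_\ell(\e x)-\theta)/\e},\label{wt}\\
 e^{2\varphi_\pm}\le e^{-c/\e}Z_\mp\quad\text{for }\e x\in\supp\chi_\pm'.\label{cut}
\end{gather}
Also $0\le Z_\pm\le1$ everywhere, and $Z_++Z_-\ge1$ on $R$.

\begin{proposition}\label{p3}
For each sufficiently small $\sigma$ there is $\beta>0$ such that, for small $\e$ and all $\psi\in\cS$,
\begin{equation}\label{mor}
 \cD[Z_*]\ge c\,\cP-C\Lambda-C(M^\sharp)^{1+s/2},
\end{equation}
where
\[
 \cP=\sum_\pm\int_B|\partial_xv_\pm|^2+\e\int_D(Z_++Z_-)\rho\ \ge\ \e M_R,
 \qquad
 \Lambda=\sum_\pm\int_{B_1}\one_{\{\rho\ge\beta\}}|v_\pm|^2 .
\]
\end{proposition}

\begin{proof}
We treat $Z_+$ and drop the index; the term $-Z_-$ is its reflection. Insert $e^\varphi\psi_x=v_x-kv$ into \eqref{vir} and integrate the cross term by parts. The term containing $\chi'|\psi_x|^2$ is nonnegative, and we discard it. With primes denoting derivatives in $X$, we obtain
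\[
 \cD[Z_+]\ge\int\chi\Big(8k|v_x|^2+\big[2\e(k^2-U)'-2\e^2k''\big]|v|^2-2c_sk\rho^s|v|^2\Big)
 -C\int_{\supp\chi'}|v|^2 .
\]
By \eqref{cut}, the last term is $o(1)\cP$. We have
\[
 (k^2-U)'=\sigma p'\cosh^{-2}X-(1-p')U' .
\]
For small $\sigma$, the points of $\supp\chi$ where $p'<1$ lie to the right of $\Sigma$. So this expression is nonnegative on $\supp\chi$, and at least $c$ on $D\cap\supp\chi$. Since $k$ is supported in $D$, the quadratic terms for the two signs add up to at least $c\,\cP$.

It remains to bound the nonlinear term. On $I$ we use \eqref{sharp} with $\xi=Z_+$, which gives the bound $C\e\cP+C(M^\sharp)^{1+s/2}$. For $B_0$, let $\Gamma=\min(\rho,\beta)^s$. The chain rule gives, almost everywhere,
\[
 \partial_x(\Gamma|v|^2)=(1+s\one_{\{\rho<\beta\}})\,\Gamma\,\partial_x|v|^2-2sk\one_{\{\rho<\beta\}}\Gamma|v|^2 .
\]
Integrate against a cutoff $0\le\xi(\e x)\le1$ which equals $1$ on $B_0$ and is supported in $B_1$. Since $k\ge c$ there,
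\[
 \int\xi\Gamma|v|^2\le C\int\xi\Gamma|v||v_x|+C\e\beta^s\int_B|v|^2+\beta^s\Lambda .
\]
By Cauchy--Schwarz, and since $\Gamma\le\beta^s$ and $\rho\le C$, it follows that
\[
 \int_{B_0}\rho^s|v|^2\le C\beta^s\cP+C\Lambda,
\]
with $C$ independent of $\beta\le1$. We choose $\beta$ small to obtain \eqref{mor}.
\end{proof}

The last term of \eqref{mor} is controlled by the mass sliding down the slopes. For a compact interval $J$ of the $T$-axis, put
\[
 \cB=\int_JM^\sharp\,dT,\qquad\cF=\int_J\pr{|zU'|}\rho\,dT,\qquad
 \cE=\sup_J\int_{\R\setminus\Sigma}g .
\]

\begin{lemma}\label{l3}
For small $\e$ and all $\psi\in\cS$, we have $\cB\le C(\cF+\cE)$.
\end{lemma}

\begin{proof}
Let $[X_2,X_3]$ be the right component of $I$, and choose $X_1<X_2$ and $X_4>X_3$ in the right slope. Apply Proposition~\ref{p1} with $N=4/s+1$, and do the same on the left. When $M^\sharp\ne0$ the terms $C\e^N$ can be absorbed. Integration over $J$ gives
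\[
 \cB\le C\int_J(G_++G_-)\,dT+C\cE,
\]
where $G_+=\int_{[X_3,X_4]}g$ and $G_-$ is its counterpart on the left.

Let $z_1$ be smooth and nondecreasing, with $z_1(-\infty)=0$ and $z_1'\ge1$ on $[X_3,X_4]$, and with $z_1'$ supported in a compact part of the right slope lying to the right of $R$. On that support $|zU'|\ge c$. Since $z_1U'\le0$, \eqref{bal} and \eqref{stress} give
\[
 G_+\le\tfrac14\frac d{dT}\pr{z_1}j+C\pr{|zU'|}\rho .
\]
Integrate over $J$, and argue in the same way for $G_-$.
\end{proof}

\section{Upper bound on the lifetime}\label{s7}

In this section we prove Theorem~\ref{t2}. It suffices to do so with a fixed multiple of $\theta$ in place of $\theta$. Choose $\ell\in(0,\lambda)$ with $d_\ell\le d_\lambda+\theta$ everywhere. Take $\ell'=\ell/2$, any ramp, and a small $\sigma<(\lambda-\ell)/3$. By \eqref{k}, $k_\pm^2\ge U_0-\ell-3\sigma>\mu$ on $B$.

\begin{proposition}\label{p4}
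For small $\e$, all $\psi\in\cS$ and all $J$, we have $\int_J\cP\,dT+\cF+\cB\le C$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p2} to $v_+$, and its reflection to $v_-$, and integrate over $(t_0,x_0)$. Since $\|\partial_xv_\pm\|_{L^2}\le C$, the times outside $J$ contribute a bounded amount. Thus, for any fixed $\nu\in(0,1)$ and small $\e$,
\[
 \int_J\Lambda\,dT\le C\nu\int_J\cP\,dT+C .
\]
Take $\nu$ small and integrate \eqref{mor}, using $|\int Z_*j|\le C$. This gives
\begin{equation}\label{PB}
 \e\int_JM_R\,dT\le\int_J\cP\,dT\le C+C\cB .
\end{equation}
Next, \eqref{bal} with $\zeta=z$ gives
\begin{equation}\label{FB}
 2\cF\le C-\int_J\pr{z'}\Pi\,dT .
\end{equation}
We split the last integral by a partition of unity $\sum_{n\in\mathbb Z}\xi(T-n)=1$, with $0\le\xi\in C_c^\infty(-1,1)$. The windows $[n-1,n+1]$ which meet $\partial J$ contribute $O(1)$. Let $\nu_1>0$. Call a window contained in $J$ \emph{heavy} if $M_R\ge\nu_1$ at some time in it.

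In a heavy window, \eqref{bal} shows that $M_I\ge\nu_1/2$ during a time $c\nu_1$. So for small $\e$ there are at most $C\nu_1^{-2}\cB$ heavy windows. By Lemma~\ref{l1} and the time translation invariance of $\cS$, each of them contributes at most $o(1)$ to the right side of \eqref{FB}, uniformly.

In the remaining windows, \eqref{sup} gives $\rho^s\le C\nu_1^{s/2}$ on $R$, and $\rho^s\le C\e^2$ on $R$ when $M^\sharp=0$. By \eqref{stress},
\[
 -\pr{z'}\Pi\le C\e^2M_R+C\nu_1^{s/2}M^\sharp
\]
in these windows. Together with \eqref{PB}, this yields
\[
 2\cF\le C+\big(C\nu_1^{s/2}+\nu_1^{-2}o(1)+C\e\big)\cB .
\]
By Lemma~\ref{l3}, $\cB\le C\cF+C$. Choosing first $\nu_1$ and then $\e$ small, we get $\cF+\cB\le C$. Now \eqref{PB} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $J$ increase to $\R$. On $D$, which contains $\{U\ge\lambda\}$, the bound on $\cP$ and \eqref{wt} give \eqref{main}. Outside $D$ we have $|z|\ge c$, and the bound on $\cF$ applies. For $0\le\zeta\in C_c^\infty(\{U>0\})$, the function $\pr\zeta\rho$ is then integrable and Lipschitz in time, so it tends to zero.

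Now assume (C). Choose $r$ so small that $K_0=[X_0-r,X_0+r]\subset\Omega$ and $d_\lambda\le S+\theta$ on $K_0$. Since $e^{2\varphi_\pm}|\psi_x|^2\le C(|\partial_xv_\pm|^2+|v_\pm|^2)$, the bound on $\cP$ gives
\[
 \int_\R G_0\,dT\le e^{(2S+6\theta)/\e},\qquad G_0:=\int_{K_0}g .
\]
To the part of $K$ on the left of $K_0$ we apply Proposition~\ref{p1}, with $X_3=X_0-r$, $X_4=X_0-r/2$ and $J\uparrow\R$. We treat the part on the right in the reflected way. This gives
\[
 M_K(T)\le G_0(T)+C\int_\R e^{-|T-T'|}G_0(T')\,dT'+C\e^{N+1}.
\]
Chebyshev's inequality proves \eqref{life}.
\end{proof}

\section{A Lyapunov functional and proof of the main result}\label{s8}

In this section we prove Theorem~\ref{t3}, again with a multiple of $\theta$ in place of $\theta$. The solutions in question lie in a class $\cS$ with fixed bounds on mass and energy, so the results of Section~\ref{s6} apply.

The natural Lyapunov functional is $\mathcal H-\lambda\mathcal N$. When $\lambda>0$, its quadratic part is indefinite outside the barrier. We correct it there so that it measures the deviation from an outgoing wave.

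Let $\lambda>0$. Choose $\lambda<\ell'<\ell<U_0$ and $r>0$ so that the interval $|X-X_0|\le3r$ lies in $\Omega$ and $d_\ell\ge S-2\theta$ on it. Let $p_1\ge0$ have a smooth square root, vanish on $(-\infty,0]$, be constant near $\ell'$, and satisfy
\[
 0\le p_1'\le1,\qquad p_1(u)\ge u-(\ell'-\lambda)/3\quad(u\le\ell').
\]
We use the ramp determined by $z^2=p_1(\ell'-U)$, and set
\[
 b=\frac{\ell'-\lambda}{6\ell'},\qquad\Theta=2(1-b)z^2,\qquad Z=z(\e x)+\e^{3/2}Z_* .
\]
With these choices
\begin{equation}\label{pos}
 U-\lambda+\Theta-z^2\ge c>0\quad\text{on }\R;
\end{equation}
indeed the left side is at least $(\ell'-\lambda)/3$. If $\lambda<0$, we take $z=\Theta=Z=0$ and any small $r$, and \eqref{pos} still holds. In both cases define
\[
 \cG(\psi)=\mathcal H(\psi)-\lambda\mathcal N(\psi)+\pr\Theta\rho-\int Zj-\mathcal A(\eta),
 \qquad\mathcal A(\psi)=\int\Big(|\psi_x|^2+\mu\rho-\frac{\rho^{s+1}}{s+1}\Big).
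\]

By the implicit function theorem, any $\psi$ close in $H^1$ to the orbit of $\eta$ can be written as
\begin{equation}\label{dec}
 \psi=e^{i\gamma}(\eta_a+w),\qquad\eta_a:=\eta(\cdot-a),\qquad
 \int\eta_a'\RE w=\int\eta_a\IM w=0 .
\end{equation}
Here $a$ and $w$ depend continuously on $\psi$, and $\|w\|_{H^1}$ is comparable to the distance to the orbit. The following lemma is proved in Appendix~\ref{aB}.

\begin{lemma}\label{l4}
There is $\delta_1>0$ such that, for small $\e$, if \eqref{dec} holds with $\|w\|_{H^1}\le\delta_1$ and $|\e a-X_0|\le r$, then
\[
 \|w\|_{H^1}^2+U(\e a)-U_0\le C\cG(\psi)+C'\big(\e^2+(\mathcal N(\psi)-m)^2\big).
\]
The data in Theorem~\ref{t3} satisfy $\cG(\psi(0))\le C(\delta^2+\e^2)$.
\end{lemma}

\begin{proposition}\label{p5}
Let $\lambda>0$, and let $\delta_1$ and $\e$ be small. Suppose that $\|w\|_{H^1}\le\delta_1$ and $|\e a-X_0|\le r$ for $0\le t\le t_1$, where $t_1\le e^{(2S-6\theta)/\e}$. Put $\Delta^2=\e^2+\sup_{[0,t_1]}\|w\|_{H^1}^2$. Then
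\[
 \cG(\psi(t))\le\cG(\psi(0))+C\Delta^{2+s}+\e^2\qquad(0\le t\le t_1).
\]
\end{proposition}

\begin{proof}
By the conservation laws and \eqref{bal},
\[
 \frac{d\cG}{dT}=\pr{\Theta'}j-\pr{z'}\Pi-2\pr{|zU'|}\rho-\e^{1/2}\cD[Z_*].
\]
Since $p_1'\le1$ we have $2|z|z'\le|U'|$, so $(zz')^2\le\frac12z'|zU'|$. Therefore
\[
 |\Theta'j|\le8(1-b)|z|z'\,|\psi||\psi_x|\le(1-b)\big(4z'|\psi_x|^2+2|zU'|\rho\big).
\]
Using \eqref{stress}, \eqref{sharp} and Proposition~\ref{p3}, we find
\[
 \frac{d\cG}{dT}\le-2b\pr{|zU'|}\rho+C\e^2M_R-c\e^{1/2}\cP+C(M^\sharp)^{1+s/2}+C\Lambda .
\]
The second term is absorbed by the third, because $\e M_R\le\cP$.

If $\delta_1$ is small, then $\rho\ge\beta$ only within a bounded distance of $a$. By \eqref{wt}, $\Lambda\le Ce^{-(2S-5\theta)/\e}$, so this term contributes at most $\e^2$ after integration over $J=[0,\e t]$. Outside $\Sigma$ the function $\eta_a$ is exponentially small, so $M_I\le\cE\le C\Delta^2$. By Lemma~\ref{l3},
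\[
 \int_J(M^\sharp)^{1+s/2}\,dT\le C\Delta^s\cB\le C\Delta^s(\cF+\Delta^2).
\]
For small $\delta_1$ and $\e$, the term $C\Delta^s\cF$ is absorbed by $-2b\cF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
At $t=0$ we have $\|w\|_{H^1}+|\e a-X_0|\le C\delta$, and $|\mathcal N(\psi)-m|\le C\delta$. Let $\lambda>0$, and let $[0,t_1]$ be an interval on which the hypotheses of Proposition~\ref{p5} hold. That proposition and Lemma~\ref{l4} give
\[
 \Delta^2+\sup_{[0,t_1]}\big(U(\e a)-U_0\big)\le C(\delta^2+\e^2)+C\Delta^{2+s}.
\]
For small $\delta_1$ and $\e$ the last term is absorbed, and \eqref{stab} holds on $[0,t_1]$. Since $U(X_0\pm r)>U_0$, for small $\delta_0$ this excludes both $\|w\|_{H^1}=\delta_1$ and $|\e a-X_0|=r$. By continuity, \eqref{stab} holds up to time $e^{(2S-6\theta)/\e}$.

If $\lambda<0$, then $\cG$ is conserved and the same argument applies for all $t\ge0$. Negative times follow by considering $\overline{\psi(-t)}$.
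\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Conditions (A)--(C) hold with $\Omega$ the open interval between the maxima and $\Sigma=\overline\Omega$. Theorem~\ref{t2} gives the local decay and the upper bound on $\mathcal T$. The free energy of $\eta$ is negative, so the datum $\eta(x-X_0/\e)$ has $\mathcal H\le mU_0$ for small $\e$. Theorem~\ref{t3} with $\delta=0$ gives $\|w\|_{H^1}=O(\e)$ and $\e a\to X_0$, uniformly on the stated time intervals. This proves the lower bound on $\mathcal T$ and the remaining assertions.
\end{proof}

\appendix
\section{The virial identities}\label{aA}

Data in $H^2$ give solutions in $C(\R;H^2)\cap C^1(\R;L^2)$, and solutions depend continuously on their data in $H^1$, locally uniformly in time \cite{Ka,Caz}. For $H^2$ solutions the balance laws, and hence \eqref{vir}, follow by direct computation. For the multiplier $\Phi(y)$ of Section~\ref{s5}, with $V=0$, we have $\partial_t\Phi(y)=-\omega j$ and $\partial_x\Phi(y)=\omega\rho$. Hence
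\[
 \frac d{dt}\int\Phi(y)j=\int\Big(-\omega j^2+4\omega\rho|\psi_x|^2+\partial_x(\omega\rho)\,\rho_x-c_s\omega\rho^{s+2}\Big).
\]
Since $4\rho|\psi_x|^2=\rho_x^2+j^2$ and $\partial_x(\omega\rho)=\omega\rho_x-\omega'\rho^2$, this is \eqref{lag}. Both sides of the time-integrated forms of \eqref{vir} and \eqref{lag} are continuous on $C([t_1,t_2];H^1)$; in \eqref{lag} this uses the fact that $y$ stays in a compact subset of $(0,m_2)$. The identities therefore extend to $H^1$ solutions.

\section{Coercivity of $\cG$}\label{aB}

We prove Lemma~\ref{l4}, writing $\|\cdot\|$ for the $H^1$ norm. The functional $\mathcal A$ is $C^2$ on $H^1$, and $\eta_a$ is a critical point. So $\mathcal A(\eta_a+w)=\mathcal A(\eta)+\mathcal L(w)+o(\|w\|^2)$, where
\[
 \mathcal L(w)=\int|w_x|^2+\mu|w|^2-\eta_a^{2s}\big((2s+1)(\RE w)^2+(\IM w)^2\big).
\]
For $0<s<2$, Weinstein's theorem \cite{W1,W2} states that
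\begin{equation}\label{wein}
 \mathcal L(w)\ge c\|w\|^2-C\Big[\Big(\int\eta_a\RE w\Big)^2+\Big(\int\eta_a'\RE w\Big)^2+\Big(\int\eta_a\IM w\Big)^2\Big].
\end{equation}
Expand $V$ to second order about $a$. The function $\eta$ is real, even and exponentially decaying, and $z=\Theta=0$ on $\Sigma$. Hence, for $|\e a-X_0|\le r$ and any small $w$,
\begin{equation}\label{exp}
 \cG(\eta_a+w)=(U(\e a)-U_0)\Big(m+2\int\eta_a\RE w\Big)+\mathcal Q(w)+O(\e^2+\e\|w\|)+o(\|w\|^2),
\end{equation}
where
\[
 \mathcal Q(w)=\mathcal L(w)+\pr{U-U_0+\Theta}{|w|^2}-2\int Z\IM(\bar ww_x).
\]
Taking $a=a_0$ and using $U(\e a_0)-U_0\le C\delta^2$, we get the bound on $\cG(\psi(0))$.

Now assume \eqref{dec}. Choose smooth functions of $X$ with $\xi_1^2+\xi_2^2=1$, where $\xi_1=1$ for $|X-X_0|\le2r$ and $\xi_1=0$ for $|X-X_0|\ge3r$. Then
\[
 \mathcal Q(w)=\mathcal Q(\xi_1w)+\mathcal Q(\xi_2w)+O(\e^2\|w\|^2).
\]
On $\supp\xi_1$ we have $U\ge U_0$, $\Theta=0$ and $|Z|\le\e^{3/2}$. So we may apply \eqref{wein} to $\xi_1w$; the three scalar products differ from those of $w$ by $O(e^{-c/\e}\|w\|)$. On $\supp\xi_2$ the function $\eta_a$ is exponentially small. Thus, with $u=\xi_2w$, \eqref{pos} gives
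\[
 \mathcal Q(u)=\int|u_x-izu|^2+\pr{U-\lambda+\Theta-z^2}{|u|^2}+O(\e^{3/2}\|u\|^2)\ge c\|u\|^2 .
\]
Altogether $\mathcal Q(w)\ge c\|w\|^2-C(\int\eta_a\RE w)^2$. Finally,
\[
 2\int\eta_a\RE w=\mathcal N(\psi)-m-\|w\|_{L^2}^2 .
\]
Inserting these relations into \eqref{exp} proves the lemma. \qed

\end{document}
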